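\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{openprob}{Open Problem}

\newcommand{\adeg}{\widetilde{\deg}}
\newcommand{\BPM}{\mathrm{BPM}}
\newcommand{\PM}{\mathrm{PM}}
\newcommand{\Match}{\mathrm{Match}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\defi}{\operatorname{def}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\E}{\mathbb{E}}

\title{The Approximate Degree and Query Complexity\\ of Matching in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

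\begin{abstract}
We show that the approximate degree of perfect matching is $\Theta(n^{3/2})$, for bipartite and for general graphs. This removes the factor $\sqrt{\log n}$ from Beniamini's bipartite bound, and improves the bound $O(n^{7/4})$ for general graphs. More generally, the least degree that approximates the property of containing $k$ disjoint edges to error $\epsilon$ is $\Theta(\min\{n^2,\,n\sqrt{k+\log(1/\epsilon)}\})$. The proof partitions the hypercube into subcubes, each of which determines the matching number while requiring few edges to be present.

We also show that the bound is nearly attained by an algorithm. A maximum matching in a general graph can be found with $O(n^{3/2}\log n)$ quantum queries, and with $O(n\log^3 n)$ bits of deterministic communication. The previous bounds were $O(n^{7/4})$ and $\widetilde O(n^{3/2})$.
\end{abstract}

\section{Introduction}

The $\epsilon$-approximate degree $\adeg_\epsilon(f)$ of a Boolean function $f$ is the smallest degree of a real polynomial that is within $\epsilon$ of $f$ on every Boolean input. At constant error it bounds quantum query complexity from below \cite{BBCMW}. We determine this quantity for the functions that ask whether a graph has a large matching.

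\begin{definition*}
Let $H$ be a graph and let $k\ge1$. The function $\Match_{H,k}:\{0,1\}^{E(H)}\to\{0,1\}$ equals $1$ when the subgraph selected by its input has $k$ disjoint edges. The perfect matching functions are
\[ \BPM_n=\Match_{K_{n,n},\,n},\qquad \PM_{2n}=\Match_{K_{2n},\,n}. \]
\end{definition*}

Beniamini \cite{Ben20} proved that the approximate degree of $\BPM_n$ lies between $\Omega(n^{3/2})$ and $O(n^{3/2}\sqrt{\log n})$. For $\PM_{2n}$, the best upper bound we know of is $O(n^{7/4})$, which follows from a quantum algorithm of Kimmel and Witter \cite{KW}. Our main result closes both gaps, for every matching size and every error up to $1/3$.

\begin{main}[The Approximate Degree of Matching]\label{thm:degree}
Let $H$ be $K_{n,n}$ or $K_{2n}$, let $1\le k\le n$, and let $0<\epsilon\le 1/3$. Then, with absolute implied constants,
\[ \adeg_\epsilon(\Match_{H,k})=\Theta\Big(\min\Big\{n^2,\ n\sqrt{k+\log(1/\epsilon)}\Big\}\Big). \]
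In particular, $\BPM_n$ and $\PM_{2n}$ both have approximate degree $\Theta(n^{3/2})$.
\end{main}

The upper bound rests on a structural statement. For edge sets $I\subseteq J$, the \emph{interval} $[I,J]$ consists of the graphs $G$ with $I\subseteq G\subseteq J$. It is a subcube in which only the edges of $I$ are required to be present. Write $\nu(G)$ for the size of a maximum matching of $G$.

\begin{main}[An Interval Partition for Matching]\label{thm:partition}
The subgraphs of any graph $H$ can be partitioned into intervals $[I,J]$ such that $\nu$ is constant on each interval and $|I|\le 3\nu(I)$.
\end{main}

For perfect matching there may be $2^{\Theta(n\log n)}$ intervals, so approximating each of them to a common accuracy would again cost a factor $\sqrt{\log n}$. Disjointness saves this factor. It forces few intervals to come close to containing any given input, and we use an approximation whose error falls quickly with the distance from the interval.

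A low-degree approximation need not come from a quantum algorithm, so it is natural to ask whether an algorithm meets Theorem \ref{thm:degree}. Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai \cite{BBEMN} showed that one does for bipartite graphs, up to logarithmic factors, and gave a near-linear communication protocol as well. They left general graphs open. We settle that case, also up to logarithmic factors.

\begin{main}[Query and Communication Complexity of Matching]\label{thm:query}
A maximum matching of an arbitrary $n$-vertex graph can be found
\begin{itemize}
\item with $O(n^{3/2}\log n)$ quantum queries to the adjacency matrix, with bounded error;
\item with $O(n\log^3 n)$ deterministic $\OR$-queries;
\item with $O(n\log^3 n)$ bits of deterministic two-party communication, for any partition of the edges.
\end{itemize}
\end{main}

The lower bounds are $\Omega(n^{3/2})$ quantum queries \cite{Zhang} and $\Omega(n\log n)$ bits \cite{HMT,BBEMN}, and we do not close the logarithmic gaps that remain. The proofs of Theorems \ref{thm:degree} and \ref{thm:query} are independent of each other.

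\subsection{Related Work}

\paragraph{Polynomials.} The exact polynomial of $\BPM_n$ was found by Beniamini and Nisan \cite{BN}, and that of its Boolean dual by Beniamini \cite{Ben20}. The upper bound in \cite{Ben20} follows from the $\ell_1$-norm of the dual, which is $2^{\Theta(n\log n)}$, by approximating the monomials one at a time as in Sherstov's work \cite{She}. It holds for errors down to $2^{-n\log n}$, and Theorem \ref{thm:degree} shows that it is tight at that error. The method was extended to bipartite $k$-matchings and unique perfect matchings in \cite{Ben22}. For $k\le n^{2/3}$ and constant error, our upper bound also follows from the $O(n\sqrt k+k^2)$-query quantum algorithm of Terao and Mori \cite{TM}. Our lower bound uses the spectral sensitivity argument of \cite{Ben20} with little change.

Theorem \ref{thm:partition} uses a reweighting due to Cygan, Gabow and Sankowski \cite{CGS}, who recover the blossoms of an optimal dual solution from the optimal matchings of vertex-deleted subgraphs. A topological relative of the theorem is the result of Holmsen and Lee \cite{HL} that the graphs with $\nu<k$ form a $(3k-3)$-Leray complex. We count nearby intervals by the sampling argument of Clarkson and Shor \cite{CS}.

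\paragraph{Queries and communication.} For general graphs the previous bounds were $O(n^{7/4})$ quantum queries \cite{KW} and $\widetilde O(n^{3/2})$ bits. Cheng, Jiang, Sawettamalya and Yu \cite{CJSY} give a simple protocol for the latter bound and discuss the obstacle to improving it: the cutting-plane method of \cite{BBEMN} is sensitive to dimension, and the dual program for general matching has exponentially many variables. Better quantum bounds were known for graphs of large odd girth \cite{Sen}. The recent algorithms of \cite{OAI,LLZ} improve the running time of general matching, and we do not use them.

Our algorithm combines the center-of-gravity cuts of \cite{BBEMN} with the grow, shrink and augment operations of Edmonds \cite{Edm65a}. A quadratic penalty decides where the search may grow, in the spirit of the balanced flows of Bernstein, Holm and Rotenberg \cite{BHR}. The new ingredient is one potential that decreases under all of these operations.

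\section{Preliminaries and Notation}

\subsection{Boolean Functions and Polynomials}

We identify a Boolean vector with its support and write $\adeg(f)=\adeg_{1/3}(f)$. Fixing some variables to constants does not increase $\adeg_\epsilon$. The \emph{dual} of $f$ is $f^\star(x)=1-f(\mathbf 1-x)$, and $\|f\|_1$ is the sum of the absolute values of the coefficients of the multilinear polynomial that equals $f$ on the cube.

The \emph{sensitivity graph} of $f$ joins two inputs when they differ in one bit and have different values. Its spectral radius is denoted $\lambda(f)$. We need two known lower bounds.

\begin{theorem}[\cite{ABKRT}]\label{thm:spectral}
Every $f:\{0,1\}^m\to\{0,1\}$ satisfies $\adeg(f)=\Omega(\lambda(f))$.
\end{theorem}

\begin{theorem}[\cite{BCWZ}]\label{thm:or}
For $0<\epsilon\le1/3$, we have $\adeg_\epsilon(\OR_m)=\Omega(\min\{m,\sqrt{m\log(1/\epsilon)}\})$.
\end{theorem}

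\subsection{Graph Theory}

Graphs on a fixed vertex set $V$ are identified with their edge sets. The \emph{deficiency} of $G$ is $\defi(G)=|V|-2\nu(G)$. A graph is \emph{factor-critical} if deleting any one vertex leaves a graph with a perfect matching. Such a graph has odd order. A family of sets is \emph{laminar} if any two of its members are nested or disjoint.

Given real edge weights $c$, a \emph{dual solution} consists of numbers $y_v\ge0$, a laminar family $\cL$ of odd vertex sets of size at least $3$, and numbers $z_S>0$ for $S\in\cL$, such that every edge $uv$ satisfies
\[ y_u+y_v+h(uv)\ge c(uv),\qquad\text{where}\quad h(uv)=\sum_{S\in\cL:\ u,v\in S}z_S. \]
Its \emph{value} is $\sum_v y_v+\sum_S z_S(|S|-1)/2$. We regard $h$ as defined on all pairs of distinct vertices.

\begin{theorem}[\cite{Edm65b}; see {\cite[Chapters 25--26]{Sch}}]\label{thm:edmonds}
The maximum weight of a matching equals the minimum value of a dual solution. Given an optimal dual solution, every maximum-weight matching covers all vertices with $y_v>0$, uses only edges whose constraint is an equality, and has exactly $(|S|-1)/2$ edges inside each $S\in\cL$.
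\end{theorem}

\subsection{Query Complexity}

An $\OR$-query asks whether a chosen set of pairs contains an edge. In the communication model the edges are divided between two players. In all of our models, computation between queries or messages is free. We obtain quantum algorithms from the following theorem.

\begin{theorem}[\cite{LL,BT}]\label{thm:guess}
Suppose that a function on $\{0,1\}^m$, with any finite range, is computed by a deterministic decision tree of depth at most $m$ in which every path receives the answer $1$ at most $t$ times. Then its bounded-error quantum query complexity is $O(\sqrt{mt})$.
\end{theorem}

\subsection{Log-Concave Measures}

\begin{theorem}[Gr\"unbaum's inequality; see {\cite[Lemma 5.12]{LV}}]\label{thm:grunbaum}
Under a log-concave probability density, every halfspace containing the mean has probability at least $1/e$.
\end{theorem}

\begin{theorem}[\cite{Pre}]\label{thm:prekopa}
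If $K$ is a convex body and $g$ is convex on $K\times\mathbb R$, then $\theta\mapsto\ln\int_K e^{-g(u,\theta)}\,du$ is concave.
\end{theorem}

\section{An Interval Partition for Matching}

In this section we prove Theorem \ref{thm:partition}. We classify graphs by their best matchings under fixed generic weights, and use duality to show that each class is an interval.

\subsection{Profiles and Cores}

Let $V=V(H)$ and $r=|V|$. Fix weights $w:E(H)\to(1,1+1/r)$ that are linearly independent over $\mathbb Q$. Different edge sets have different weights, so each $G\subseteq H$ has a unique maximum-weight matching $M(G)$. A matching with $j$ edges weighs at least $j$ and less than $j+1$. Hence $|M(G)|=\nu(G)$.

\begin{definition}
The \textbf{profile} of $G$ is the list consisting of $M(G)$ and of $M(G-v)$ for all $v\in V$. The \textbf{core} $I(G)$ is the union of these matchings.
\end{definition}

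Deleting edges outside the core does not change any of these optima. Therefore
\begin{equation}\label{eq:sandwich}
I(G)\subseteq G'\subseteq G\quad\Longrightarrow\quad G'\text{ and }G\text{ have the same profile.}
\end{equation}

\subsection{One Dual Solution for the Whole Profile}

We now pad and reweight $G$ so that all the matchings in its profile become optimal at once. Add a set $V'$ of $r+1$ new vertices and put $W=V\cup V'$. Let $G^+$ consist of $G$ and all pairs in $W$ that meet $V'$, and give these new edges $w$-weight zero. For $x\in V'$, read $G-x$ as $G$.

For each $x\in W$, every matching of $G-x$ extends by new edges to a perfect matching of $G^+-x$: match its uncovered vertices into $V'\setminus\{x\}$, and pair up what is left. Choose such an extension $P_x$ of $M(G-x)$ by a rule that depends only on the profile. Define
\[ P=\bigcup_{x\in W}P_x,\qquad \mu(x)=w(M(G-x)),\qquad c(uv)=w(uv)+\mu(u)+\mu(v)+L, \]
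where $L=2r(r+1)$. Put $\Lambda=rL+\sum_{x\in W}\mu(x)$. Any matching $P'$ that covers exactly $W\setminus\{x\}$ satisfies
\begin{equation}\label{eq:shift}
c(P')=w(P')-\mu(x)+\Lambda.
\end{equation}

\begin{lemma}\label{lem:dual}
Every $P_x$ is a maximum-weight matching of $(G^+,c)$, of weight $\Lambda$. Every optimal dual solution has the following properties:
\begin{enumerate}
\item[(a)] $y=0$, and $h(e)=c(e)$ for every $e\in P$;
\item[(b)] every $S\in\cL$ induces a connected subgraph of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $c$-weight lies in $[L,L+2r+2]$, so a matching with fewer than $r$ edges weighs less than $rL$. A matching with $r$ edges misses exactly one vertex $x$, and its $w$-weight is at most $\mu(x)$. The first claim now follows from \eqref{eq:shift}.

Since $P_x$ misses $x$, Theorem \ref{thm:edmonds} gives (a). For $x\in S\in\cL$, it also shows that $P_x$ matches $S\setminus\{x\}$ perfectly. If $P[S]$ were disconnected, it would have a component of odd order and a vertex $x$ outside that component. Then $P_x$ would match the component perfectly, which is impossible.
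\end{proof}

\subsection{Proof of Theorem \ref{thm:partition}}

\begin{lemma}\label{lem:union}
If $G_1$ and $G_2$ have the same profile, then so does $G_1\cup G_2$.
\end{lemma}

\begin{proof}
The two graphs share $P$, $\mu$, $c$ and $\Lambda$. Take optimal dual solutions for $G_1^+$ and $G_2^+$, with families $\cL_1,\cL_2$ and functions $h_1,h_2$. The members of a laminar family that contain a given vertex $b$ form a chain. Consequently, for distinct $a,b,d$,
\begin{equation}\label{eq:ultra}
h_2(ad)\ge\min\{h_2(ab),h_2(bd)\}.
\end{equation}

We claim that $h_2\ge h_1$ on all pairs. Suppose that $h_1(uv)>0$, and let $S$ be the smallest member of $\cL_1$ containing $u$ and $v$. By Lemma \ref{lem:dual}, there is a path from $u$ to $v$ in $P[S]$, and each edge $f$ on it satisfies
\[ h_2(f)=c(f)=h_1(f)\ge h_1(uv). \]
Applying \eqref{eq:ultra} along the path proves the claim.

The second dual solution is therefore feasible for $(G_1\cup G_2)^+$, so no matching of that graph has $c$-weight above $\Lambda$. Extend any matching of $(G_1\cup G_2)-x$ and apply \eqref{eq:shift}. Its $w$-weight is at most $\mu(x)$. Hence $M(G_1-x)$ remains optimal in the union, for every $x\in W$.
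\end{proof}

\begin{lemma}\label{lem:core}
Every $G\subseteq H$ satisfies $|I(G)|\le3\nu(G)$.
\end{lemma}

\begin{proof}
Let $M=M(G)$, and let $P_0=P_x$ for some $x\in V'$, so that $P_0$ extends $M$. Let $T\subseteq\mathbb R$ be the rational span of the numbers $w(f)$ for $f\in M$ and $\mu(v)$ for $v$ covered by $M$. Then $\dim_{\mathbb Q}T\le3\nu(G)$. If $M$ does not cover $x$, then $\mu(x)=w(M)$. Thus $T$ contains every value of $\mu$, and it contains $w(f)$ for every $f\in P_0$.

Fix an optimal dual solution and an edge $e\in I(G)$. Since $h(e)=c(e)>0$, there is a smallest $S\in\cL$ containing $e$. The maximal members of $\cL$ strictly inside $S$, together with the remaining vertices of $S$ as singletons, split $S$ into $t\ge2$ odd parts. Of the $(|S|-1)/2$ edges of $P_0$ inside $S$, at most $(|S|-t)/2$ lie within parts. So some $f\in P_0$ joins two parts, and $S$ is the smallest member containing $f$. Therefore
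\[ c(e)=h(e)=h(f)=c(f). \]
Cancelling $L$ gives $w(e)\in T$. The weights are linearly independent, so there are at most $\dim_{\mathbb Q}T$ such edges $e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partition}]
Consider all subgraphs of $H$ with a given profile. They share a core $I$ and a matching number. By Lemma \ref{lem:union}, their union $J$ has the same profile. By \eqref{eq:sandwich}, they form exactly the interval $[I,J]$. Lemma \ref{lem:core} bounds $|I|$.
\end{proof}

\subsection{A Corollary: The $\ell_1$-norm of $\PM_{2n}^\star$}

The partition extends the norm bound of \cite{Ben20} to general graphs.

\begin{corollary}
If $H$ has $m$ edges, then $\|\Match_{H,k}^\star\|_1\le(2m+2)^{3k}$. Moreover, $\|\PM_{2n}^\star\|_1=2^{\Theta(n\log n)}$.
\end{corollary}

\begin{proof}
Summing over the intervals with $\nu(I)<k$ gives
\[ \Match_{H,k}^\star(x)=\sum_{[I,J]}\ \prod_{e\in I}(1-x_e)\prod_{e\notin J}x_e. \]
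Different intervals have different cores, so there are at most $(m+1)^{3k}$ terms. Each has norm at most $2^{3k}$. For the lower bound, $\BPM_n^\star$ is a restriction of $\PM_{2n}^\star$. Restrictions do not increase the norm, and $\|\BPM_n^\star\|_1=2^{\Theta(n\log n)}$ by \cite{Ben20}.
\end{proof}

\section{The Upper Bound on $\adeg_\epsilon(\Match_{H,k})$}

The upper bound holds for any function that has a partition of this kind.

\begin{theorem}\label{thm:general}
Let $f:\{0,1\}^m\to\{0,1\}$, and let $D\ge2$ be an integer. Suppose that $f^{-1}(0)$ is a disjoint union of intervals $[I_i,J_i]$ with $|I_i|\le D$. Then $f$ can be approximated to error $2^{-D}$ by a polynomial of degree at most $8\sqrt{mD}$.
\end{theorem}

The proof needs two lemmas. The first counts the intervals that an input misses by exactly $j$ elements.

\begin{lemma}\label{lem:count}
Let $X\subseteq[m]$ and $j\ge1$. At most $(e(1+j/D))^D$ indices $i$ satisfy both $I_i\subseteq X$ and $|X\setminus J_i|=j$.
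\end{lemma}

\begin{proof}
Keep each element of $X$ independently with probability $q=D/(D+j)$. For each index in question, the resulting set lies in $[I_i,J_i]$ with probability
\[ q^{|I_i|}(1-q)^j\ge(1+j/D)^{-D}(1+D/j)^{-j}\ge(e(1+j/D))^{-D}. \]
These events are disjoint.
\end{proof}

The second gives a test for zero whose error decays faster than this count grows. Products of a Chebyshev factor and a factor vanishing at small integers are a standard tool; see \cite{She}.

\begin{lemma}\label{lem:test}
For $2\le D\le m$, there is a univariate polynomial $p$ of degree at most $D+6\sqrt{mD}$ such that $p(0)=1$, $p(1)=\dots=p(D)=0$, and
\[ |p(j)|\le(e/64)^D(D/j)^{2D}\qquad\text{for all integers }D<j\le m. \]
\end{lemma}

\begin{proof}
Let $\ell=\lceil2\sqrt{m/D}\rceil$, and let $T_\ell$ be the Chebyshev polynomial of degree $\ell$. Recall that $T_\ell(1)=1$, $T_\ell'(1)=\ell^2$, and $|T_\ell|\le1$ on $[-1,1]$. Hence
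\[ g(t)=\frac{m\,(1-T_\ell(1-2t/m))}{2\ell^2t} \]
is a polynomial of degree $\ell-1$ with $g(0)=1$. For $0<t\le m$, it satisfies $0\le g(t)\le m/(\ell^2t)\le D/(4t)$. Put
\[ p(t)=g(t)^{3D}\prod_{i=1}^D(1-t/i). \]
At an integer $j>D$, the product has absolute value $\binom{j-1}{D}\le(ej/D)^D$, which gives the stated estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
If $D>m$, the exact polynomial of $f$ suffices. Otherwise take
\[ \widetilde f(x)=1-\sum_i\ p\Big(\sum_{a\notin J_i}x_a\Big)\prod_{a\in I_i}x_a. \]
Its degree is at most $2D+6\sqrt{mD}\le8\sqrt{mD}$. On an input $X$, the $i$th term vanishes unless $I_i\subseteq X$, and then it equals $p(|X\setminus J_i|)$. The terms with $X\subseteq J_i$ add up to $1-f(X)$, and those with $1\le|X\setminus J_i|\le D$ vanish. By the two lemmas,
\[ |\widetilde f(X)-f(X)|\le\sum_{j>D}\Big(\frac{2ej}{D}\Big)^D\Big(\frac e{64}\Big)^D\Big(\frac Dj\Big)^{2D}
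\le\Big(\frac{e^2}{32}\Big)^D\int_D^\infty\Big(\frac Dt\Big)^D dt. \]
The integral equals $D/(D-1)\le2$, and $e^2/32<1/4$. So the error is at most $2^{-D}$.
\end{proof}

\begin{corollary}\label{cor:upper}
For every graph $H$ with $m$ edges, every $k\ge1$ and every $0<\epsilon\le1/3$,
\[ \adeg_\epsilon(\Match_{H,k})\le\min\Big\{m,\ 8\sqrt{m\,(3k+\lceil\log_2(1/\epsilon)\rceil)}\Big\}. \]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:general} to the intervals of Theorem \ref{thm:partition} with $\nu(I)<k$, taking $D=3k+\lceil\log_2(1/\epsilon)\rceil$.
\end{proof}

\section{The Lower Bound on $\adeg_\epsilon(\Match_{H,k})$}

We first restrict to an instance in which a matching of the required size leaves many vertices free.

\begin{lemma}\label{lem:restrict}
Let $1\le k\le n$. There are integers $1\le b\le a$, with $b\ge k/3$ and $a-b+1\ge n/3$, such that $\Match_{K_{a,a},b}$ is a restriction of $\Match_{K_{n,n},k}$.
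\end{lemma}

\begin{proof}
Put $j=\lfloor k/3\rfloor$, $a=n-j$ and $b=k-2j$. The inequalities follow from $a-b=n-k+j$. Designate $j$ vertices on each side, and fix all edges touching them to be present. Removing these vertices destroys at most $2j$ edges of any matching. Conversely, a matching of size $b$ on the other vertices leaves $a-b\ge j$ of them free on each side, so it extends to a matching of size $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
The upper bound is Corollary \ref{cor:upper}. Since $K_{n,n}\subseteq K_{2n}$, it suffices to prove the lower bound for the function $f=\Match_{K_{a,a},b}$ of Lemma \ref{lem:restrict}.

Consider the inputs that are matchings of size $b-1$ or $b$. They induce a biregular bipartite subgraph of the sensitivity graph, with degrees $(a-b+1)^2$ and $b$. Its spectral radius is $(a-b+1)\sqrt b$, so $\lambda(f)=\Omega(n\sqrt k)$. Theorem \ref{thm:spectral} gives $\adeg_\epsilon(f)\ge\adeg(f)=\Omega(n\sqrt k)$.

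Next, fix a matching of size $b-1$ to be present. Leave free the pairs disjoint from it, and fix all other pairs to be absent. The resulting function is $\OR$ on $(a-b+1)^2\ge n^2/9$ bits. Theorem \ref{thm:or} gives $\adeg_\epsilon(f)=\Omega(\min\{n^2,n\sqrt{\log(1/\epsilon)}\})$. The larger of the two bounds has the required order.
\end{proof}

\section{Nearly Optimal Query Bounds for General Matching}

From now on, $G$ is an unknown graph on a set $V$ of $n$ vertices, and $n$ is sufficiently large. An \emph{edge search} specifies a set $Q$ of pairs. It returns an edge of $G$ in $Q$, or reports that there is none. Theorem \ref{thm:query} will follow from the next result.

\begin{theorem}\label{thm:search}
There is a deterministic algorithm that finds a maximum matching of $G$ using $O(n\log^2n)$ edge searches.
\end{theorem}

The algorithm keeps one dual variable for each blossom it has already found and each inner vertex, so the dimension never exceeds $n$. Growing the search structure adds variables, which must be paid for. We allow growth only at blossoms whose variable has a large mean, and there a quadratic penalty covers the cost.

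\subsection{Configurations}

Let $G_0\subseteq G$ be the graph of edges returned so far.

\begin{definition}\label{def:config}
A \textbf{configuration} consists of a partition of $V$ into a set $C$, a set $A$ of \textbf{inner vertices} and a family $\cB$ of \textbf{blossoms}, together with a relation $F\subseteq A\times\cB$, such that:
\begin{enumerate}
\item[(i)] $G_0[C]$ has a perfect matching, and $G_0[B]$ is factor-critical for each $B\in\cB$;
\item[(ii)] if $(a,B)\in F$, then $G_0$ has an edge from $a$ to $B$;
\item[(iii)] $|N(X)|\ge|X|$ for every $X\subseteq A$, where $N(X)\subseteq\cB$ is the neighbourhood of $X$ under $F$.
\end{enumerate}
Its \textbf{surplus} is $s=|\cB|-|A|$.
\end{definition}

By Hall's theorem, $F$ matches $A$ into $\cB$. By (i) and (ii), this extends to a matching of $G_0$ that misses exactly $s$ vertices. Thus $s\ge\defi(G)$, and it suffices to reach equality.

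The \emph{nodes} of a configuration are the elements of $\cN=A\cup\cB$. For a node $x$, let $|x|$ be the number of vertices in it, so $|a|=1$ for $a\in A$. Given an accuracy $\delta\in[1,n]$, set
\[ \kappa=4\ln n,\qquad\gamma=80\ln n,\qquad\beta=8\gamma n/\delta. \]
We associate with the configuration a polytope and two functions:
\begin{gather*}
K=\{u\in[0,1]^{\cN}:\ u_a\ge u_B\text{ for all }(a,B)\in F\},\\
\val(u)=\sum_{B\in\cB}u_B-\sum_{a\in A}u_a,\qquad
\Phi(u)=-\beta\val(u)+\gamma\sum_{x\in\cN}|x|\,u_x^2.
\end{gather*}
Matching $A$ into $\cB$ shows that $\val(u)\le s$ on $K$. The polytope has nonempty interior, as it contains the box
\[ \Omega=[\tfrac12,1]^A\times[0,\tfrac12]^{\cB}. \]
Define
\[ Z=\int_K e^{-\Phi(u)}\,du,\qquad\Psi=\ln Z+\kappa|\cN|. \]
An integral in dimension zero means evaluation at the single point. We write $\E$ for expectation under the log-concave density $e^{-\Phi}/Z$ on $K$, and put $\bar u=\E u$. The quantity $\Psi$ is our potential.

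\subsection{The Algorithm}

Initially every vertex is a blossom of its own, and $A$, $C$ and $F$ are empty. We run one \emph{phase} for each $\delta=n/2^j$, with $j=0,1,\dots,\lfloor\log_2n\rfloor$, carrying the configuration from one phase to the next. A phase repeats the step below. Ties are broken by a fixed rule, and pairs of $F$ that involve a removed node are discarded.

\begin{description}
\item[Dissolve.] If some nonempty $X\subseteq A$ has $|N(X)|=|X|$, move $X$ and all blossoms of $N(X)$ into $C$. This completes the step.
\end{description}

If there is no such $X$, perform an edge search. The set $Q$ contains the pair $bv$ whenever
\begin{itemize}
\item $b$ lies in a blossom $B$ with $\bar u_B\ge1/2$, and $v\notin B$; and
\item either $v\notin A$, or $v\in A$ and $\bar u_v<\bar u_B$.
\end{itemize}
If the search finds no edge, the phase ends. Otherwise it returns such an edge $bv$, and exactly one of the following applies.

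\begin{description}
\item[Cut.] If $v\in A$, add $(v,B)$ to $F$.
\item[Grow.] If $v\in C$, let $v'$ be its partner in a perfect matching of $G_0[C]$. Make $v$ an inner vertex and $\{v'\}$ a blossom. Add $(v,B)$ and $(v,\{v'\})$ to $F$.
\item[Augment.] If $v$ lies in a blossom $B'$, and $F$ can match $A$ into $\cB\setminus\{B,B'\}$, move $B$ and $B'$ into $C$.
\item[Shrink.] If $v$ lies in a blossom $B'$ and there is no such matching, choose an inclusion-minimal $X\subseteq A$ with $|N(X)\setminus\{B,B'\}|<|X|$. Merge $X$ and the blossoms of $N(X)$ into one blossom $B^*$. Relate a remaining inner vertex to $B^*$ if it was related to a member of $N(X)$.
\end{description}

\begin{lemma}\label{lem:valid}
Each step produces a configuration and does not increase $s$. In a Shrink step, $|N(X)|=|X|+1$ and $B,B'\in N(X)$.
\end{lemma}

\begin{proof}
Cut and Grow plainly preserve Definition \ref{def:config} and the surplus. In Augment, the edge $bv$ extends to a perfect matching of $B\cup B'$. Condition (iii) holds by assumption, and $s$ drops by $2$.

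In Dissolve, $F$ matches $X$ onto $N(X)$, so the vertices moved have a perfect matching. The surplus is unchanged. Every $Y\subseteq A\setminus X$ retains $|N(X\cup Y)|-|X|\ge|Y|$ neighbours.

In Shrink, Dissolve did not apply, so $|N(Y)|>|Y|$ for all nonempty $Y\subseteq A$. With the choice of $X$, this forces $|N(X)|=|X|+1$ and $B,B'\in N(X)$. In particular, $s$ is unchanged. To see that $G_0[B^*]$ is factor-critical, delete a vertex $x\in B^*$.
\begin{itemize}
\item If $x$ lies in $B''\in N(X)$, the strict Hall inequalities give a matching of $X$ onto $N(X)\setminus\{B''\}$.
\item If $x\in X$, the minimality of $X$ gives a matching of $X\setminus\{x\}$ onto $N(X)\setminus\{B,B'\}$. We add the edge $bv$ to it.
\end{itemize}
In both cases, each old blossom in $N(X)$ has exactly one vertex deleted or matched outside it, and its other vertices can be matched internally.

Finally, let $Y\subseteq A\setminus X$. If $N(Y)$ is disjoint from $N(X)$, it is unchanged. Otherwise its new size is $|N(X\cup Y)|-|N(X)|+1\ge|Y|$.
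\end{proof}

\subsection{Analysis of the Potential}

Throughout this subsection, $\delta$ is fixed. The first lemma says that removing variables raises $\ln Z$ by less than $\kappa$ per variable, provided that the new polytope embeds in the old one with the same values of $\Phi$.

\begin{lemma}\label{lem:section}
Let $R\subseteq\cN$ be nonempty and let $K'\subseteq[0,1]^{\cN\setminus R}$ be convex. Let $\iota:K'\to K$ be an affine map that leaves the coordinates outside $R$ unchanged. Then
\[ Z\ge e^{1-\kappa|R|}\int_{K'}e^{-\Phi(\iota(u'))}\,du'. \]
\end{lemma}

\begin{proof}
Put $\eta=n^{-3}$. Let $\xi$ range over the points of $\Omega$ whose coordinates outside $R$ equal $1/2$. This is an $|R|$-dimensional box of volume $2^{-|R|}$. The map
\[ (u',\xi)\longmapsto(1-\eta)\iota(u')+\eta\xi \]
is injective and takes values in $K$. Its Jacobian is $(1-\eta)^{|\cN\setminus R|}\eta^{|R|}\ge\frac12\eta^{|R|}$.

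On the unit cube, $\Phi$ varies by at most $(\beta+\gamma)n\le9\gamma n^2\le1/\eta$. By convexity, its value at the image point is at most $\Phi(\iota(u'))+1$. Hence $Z$ is at least $\frac1{2e}(2n^3)^{-|R|}$ times the stated integral. For large $n$, this factor is at least $e\,n^{-4|R|}$.
\end{proof}

\begin{lemma}\label{lem:range}
Every configuration satisfies $\beta s-\gamma n\le\Psi\le\beta s+\kappa n$.
\end{lemma}

\begin{proof}
The upper bound holds because $-\Phi\le\beta s$ on $K$ and $K$ has volume at most $1$. If $\cN$ is empty, then $\Psi=s=0$. Otherwise, apply Lemma \ref{lem:section} with $R=\cN$ and with $\iota$ equal to the all-ones point. This gives $\Psi\ge-\Phi(\mathbf1)\ge\beta s-\gamma n$.
\end{proof}

\begin{lemma}\label{lem:growth}
If a blossom $B$ has $\bar u_B\ge1/2$, then $\E\,e^{-\gamma u_B^2}\le e^{-\gamma/8}$.
\end{lemma}

\begin{proof}
The function
\[ \Phi(u)-\theta u_B+\frac{\theta^2}{4\gamma}=\big(\Phi(u)-\gamma u_B^2\big)+\gamma\Big(u_B-\frac\theta{2\gamma}\Big)^2 \]
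is jointly convex in $(u,\theta)$. By Theorem \ref{thm:prekopa}, the function $\ln\E\,e^{\theta u_B}-\theta^2/(4\gamma)$ is concave in $\theta$. It therefore lies below its tangent at zero, which is $\theta\bar u_B$. Taking $\theta=-\gamma/2$ gives $\E\,e^{-\gamma u_B/2}\le e^{-3\gamma/16}$. Now use $u_B^2\ge u_B/2-1/16$.
\end{proof}

\begin{lemma}\label{lem:progress}
Every step that does not end the phase decreases $\Psi$ by at least $1/3$.
\end{lemma}

\begin{proof}
Write $K'$, $\Phi'$, $Z'$ and $\Psi'$ for the quantities after the step.

\emph{Cut.} The step removes the part of $K$ where $u_v<u_B$. This halfspace contains $\bar u$, so Theorem \ref{thm:grunbaum} gives $Z'\le(1-1/e)Z$. The nodes are unchanged.

\emph{Grow.} There are two new coordinates $p=u_v$ and $q=u_{\{v'\}}$ in $[0,1]$, subject to $p\ge u_B$ and $p\ge q$. They add
\[ \beta(p-q)+\gamma(p^2+q^2)\ge\gamma u_B^2 \]
to $\Phi$. By Lemma \ref{lem:growth}, $Z'\le e^{-\gamma/8}Z$. Thus $\Psi'-\Psi\le2\kappa-\gamma/8=-2\ln n$.

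\emph{Dissolve and Augment.} Let $R$ be the set of removed nodes, and let $\iota$ extend a point of $K'$ by zeros. No pair of $F$ relates a removed inner vertex to a surviving blossom, so $\iota(K')\subseteq K$. Also $\Phi\circ\iota=\Phi'$. Lemma \ref{lem:section} gives $\ln Z'\le\ln Z+\kappa|R|-1$. The number of nodes drops by $|R|$, so $\Psi'\le\Psi-1$.

\emph{Shrink.} Identify the coordinate of $B^*$ with that of $B$, and let $R=(X\cup N(X))\setminus\{B\}$. Let $\iota$ copy this coordinate to every node of $R$. The definition of the new relation ensures that $\iota(K')\subseteq K$. The map preserves $\val$ because $|N(X)|=|X|+1$. It preserves the quadratic term because the sizes of the merged nodes add up to $|B^*|$. So $\Phi\circ\iota=\Phi'$, and again $\Psi'\le\Psi-1$.
\end{proof}

It remains to show that a failed search certifies that the current matching is nearly maximum.

\begin{lemma}\label{lem:end}
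When a phase ends, $s\le\defi(G)+\delta/2$.
\end{lemma}

\begin{proof}
We may assume that $\cN$ is nonempty. A probability density $\rho$ supported in the unit cube satisfies $\int\rho\ln\rho\ge0$, by Jensen's inequality. For $\rho=e^{-\Phi}/Z$, this reads $\E\Phi\le-\ln Z$. Convexity and Lemma \ref{lem:range} now give
\[ -\beta\val(\bar u)\le\Phi(\bar u)\le\E\Phi\le-\ln Z\le-\beta s+(\gamma+\kappa)n. \]
Hence $\val(\bar u)\ge s-2\gamma n/\beta=s-\delta/4$.

For $0<t\le1$, let $A_t$ and $\cB_t$ be the inner vertices and blossoms whose coordinate in $\bar u$ is at least $t$. Put $g(t)=|\cB_t|-|A_t|$. Since $\bar u\in K$, the indicator vector of $A_t\cup\cB_t$ lies in $K$, and so $g(t)\le s$. Moreover,
\[ \int_0^1(s-g(t))\,dt=s-\val(\bar u)\le\delta/4. \]
Therefore some $t\ge1/2$ has $g(t)\ge s-\delta/2$.

The last search found no edge, so every edge of $G$ leaving a blossom of $\cB_t$ ends in $A_t$. Blossoms have odd size. In any matching of $G$, each of these blossoms thus has a vertex that is unmatched or matched into $A_t$. It follows that $\defi(G)\ge g(t)$.
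\end{proof}

\subsection{Proofs of Theorems \ref{thm:search} and \ref{thm:query}}

\begin{proof}[Proof of Theorem \ref{thm:search}]
A phase with accuracy $\delta$ starts with $s\le\defi(G)+\delta$. This is trivial for the first phase, and follows from Lemma \ref{lem:end} for the others. Since $s\ge\defi(G)$ always holds, $s$ drops by at most $\delta$ during the phase. By Lemma \ref{lem:range}, the potential drops by at most
\[ \beta\delta+(\gamma+\kappa)n\le10\gamma n. \]
By Lemma \ref{lem:progress}, the phase ends after at most $30\gamma n+1=O(n\log n)$ searches. There are $O(\log n)$ phases. The last has $\delta<2$, so it ends with $s=\defi(G)$. The configuration then yields a maximum matching among the known edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:query}]
An edge search takes $O(\log n)$ $\OR$-queries, by binary search on $Q$. It also takes $O(\log n)$ bits of communication: both players know $Q$, and each sends one edge of theirs in $Q$ if there is one.

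For the quantum bound, implement the searches by ordinary edge queries, remembering all answers. If $Q$ contains a known edge, return it. Otherwise query the unqueried pairs of $Q$ in a fixed order, stopping at the first edge. No pair is queried twice, and each search receives the answer $1$ at most once. Theorem \ref{thm:guess} applies with $m=\binom n2$ and $t=O(n\log^2n)$, and gives $O(n^{3/2}\log n)$ quantum queries.
\end{proof}

\subsection{Open Problems}

For bipartite graphs, the algorithm of \cite{BBEMN} uses only $O(n\log n)$ edge searches, so Theorem \ref{thm:guess} gives $O(n^{3/2}\sqrt{\log n})$ quantum queries in that case. Theorem \ref{thm:degree} shows that approximate degree cannot prove any of these logarithmic factors necessary.

\begin{openprob}
Is the quantum query complexity of perfect matching $\Theta(n^{3/2})$? By Theorem \ref{thm:guess}, an algorithm using $O(n)$ edge searches would suffice.
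\end{openprob}

\begin{openprob}
Is the deterministic communication complexity of perfect matching $\Theta(n\log n)$?
\end{openprob}

\end{document}
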